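\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\state}[1]{\medskip\noindent{\bf #1}\ \ }
\newcommand{\pf}{\medskip\noindent{\it Proof}:\ \ }
\newcommand{\step}[1]{\medskip{\it Step #1}:\ \ }

\title{A Liouville Theorem for the Generalized KdV Equation
with a Generic Nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for a Baire generic smooth nonlinearity, solitary waves are the
only non-dispersive solutions of the generalized Korteweg-de Vries equation.
The solutions may have any size and need not be close to a solitary wave. Hence
a generic equation has no exponentially localized breathers and no elastic
collisions. Moreover, every bounded solution which carries mass to the right at
a positive speed has a solitary wave at its front along a sequence of times.
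The proof combines weak continuity of the flow and local smoothing with two
facts: a crest of varying height radiates, and a monotonicity formula holds
when all crests have constant height.
\end{abstract}

\section{Introduction}

This paper concerns large solutions of the generalized Korteweg-de Vries
equation
\begin{equation}\label{eq}
\partial_tu+\partial_x\big(\partial_x^2u+f(u)\big)=0,\qquad x\in\R,
\end{equation}
where $f\in C^\infty(\R)$ is real and $f(0)=f'(0)=0$. A {\em solution} on an
interval $I$ is a real function $u\in L^\infty(I,H^1(\R))$ which satisfies
\eqref{eq} in the sense of distributions. A {\em solitary wave} is a solution
$Q(x-ct)$ with $c>0$ and $Q\neq0$, so that $Q''+f(Q)=cQ$.

The soliton resolution conjecture predicts that, apart from exceptional
equations, solitary waves are the only structures which do not disperse. It is
known in various forms for integrable models; see \cite{ES} for the KdV
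equation and \cite{GGM,BKV} for recent results on the Benjamin-Ono equation.
Without integrability, the main approach is that of Martel and Merle
\cite{MM1,MM2,MM3}. Weak continuity of the flow produces a limit solution
which does not disperse, and a Liouville theorem identifies it as a solitary
wave. Their Liouville theorems assume that the solution is close to a solitary
wave. For large solutions, Laurent and Martel \cite{LM} proved smoothness and
exponential decay. Friedrich \cite{Fr} classified non-dispersive solutions near
a sum of decoupled solitary waves, and without this restriction in integrable
cases. We study the following problem: Does the Liouville property hold for
non-integrable equations with no closeness assumption?

Some condition on $f$ is necessary, because the KdV equation has
multi-solitons and the modified KdV equation also has breathers (cf.\
\cite{AM}). Thus the problem contains two others, which have been solved in
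particular regimes. Collisions are known to be inelastic for $f(u)=u^4$ under
conditions on the speeds \cite{MM4,MM5}, and for general non-integrable $f$
when the waves are small and of very different sizes \cite{Mu}. Standing
breathers were excluded under sign or smallness conditions in \cite{MP}. The
expectation that solitary waves attract all solutions of a {\em generic}
equation has been put forward by Komech; see \cite{KK}.

We answer the question affirmatively for generic $f$. Our Lemma 2.4 is akin to the
principle of Goubet and Molinet \cite{GoM} and of Cui and Kenig \cite{CK}:
local smoothing gives enough compactness to pass to weak limits in the
equation. We apply the lemma while both the solution and the nonlinearity vary. It
shows that the sets of exceptional nonlinearities are closed, and it provides
invariant measures which describe the long-time behavior.

To state the results, fix an integer $p\geq2$ and any $f_*\in C^\infty(\R)$
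with $f_*(0)=f_*'(0)=0$. Let $\mathcal X$ be the Fr\'echet space of real
functions $g\in C^\infty(\R)$ which are bounded together with all their
derivatives and satisfy $g(s)=O(|s|^p)$ at $0$. For a solution on $\R$ we
consider two conditions. The first says that no mass disperses: for some
$\beta>0$,
\begin{equation}\label{N}
\lim_{t\to+\infty}\int_{x<\beta t}u^2\,dx=
\lim_{t\to-\infty}\int_{x>\beta t}u^2\,dx=0.
\end{equation}
The second allows motion in either direction: for some $\alpha>0$ and some
function $y(t)$,
\begin{equation}\label{L}
\sup_{t\in\R}\|e^{\alpha|x-y(t)|}u(t)\|_2<\infty.
\end{equation}

\state{Theorem 1.1}{\em There is a dense $G_\delta$ set
$\mathcal G\subset\mathcal X$ with the following property. If $g\in\mathcal G$
and $f=f_*+g$, then every nonzero solution of \eqref{eq} on $\R$ which
satisfies \eqref{N} or \eqref{L} is a solitary wave.}

\medskip
Condition \eqref{N} holds if $u(t,\cdot+y(t))$ is precompact in $L^2$ and
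$y'\geq\mbox{const}>0$. It also holds if $u$ is asymptotic in $L^2$ to a finite
sum of solitary waves both as $t\to-\infty$ and as $t\to+\infty$. So for these
$f$ {\em no} collision is elastic, whatever the number, sizes and speeds of the
waves. Condition \eqref{L} covers exponentially localized breathers of any
velocity.

Let $\mathcal S$ be the set of all profiles of solitary waves, and let
$d(v,w)=\sup_xe^{-|x|}|v(x)-w(x)|$. On bounded sets of $H^1$, $d$ induces the
weak topology.

\state{Theorem 1.2}{\em Let $f$ be as in Theorem 1.1 and let $u$ be any
solution on $[0,\infty)$. Then the following assertions hold:

$(i)$ For every Lipschitz function $\gamma$ with $\gamma'\geq{\rm const}>0$,
$$
\lim_{T\to\infty}\frac1T\int_0^T
d\big(u(t,\cdot+\gamma(t)),\,\mathcal S\cup\{0\}\big)\,dt=0.
$$

$(ii)$ Either $\|u(t)\|_{L^2(x>\beta t)}\to0$ as $t\to\infty$ for every
$\beta>0$, or there are $Q\in\mathcal S$ and sequences $t_n,x_n,R_n\to\infty$
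with $\liminf x_n/t_n>0$ such that}
$$
\|u(t_n)-Q(\cdot-x_n)\|_{L^2(x>x_n-R_n)}\to0.
$$

For $f_*(s)=s^2,s^3,s^4$ the conservation laws bound the $H^1$ norm, so that
Theorem 1.2 concerns arbitrary data in $H^1$. We stress that the theorems do not
decide the problem for an individual nonlinearity such as $s^4$, and that
Theorem 1.2 is weaker than full soliton resolution; see the remark at the end
of Section 5.

The proof of Theorem 1.1 has two parts. A rapidly oscillating perturbation of
$f$ forces a crest of varying height to emit short waves, and we deduce that,
for generic $f$, the crests of a localized solution have constant height. That
resonance with linear waves destroys bound states is a familiar idea
\cite{Si,SW,GGSZ}, used there in perturbative regimes. We then show, for any
$f$ which is not flat at $0$, that constant heights force a solitary wave. The
key identity \eqref{mono} uses the solution itself as a weight. It is related
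in spirit to Martel's virial identity for the linearized equation \cite{Ma}.

Section 2 reviews the monotonicity and smoothing estimates and the weak
continuity of the flow. Section 3 contains the estimates on radiation and the
construction of $\mathcal G$. Theorems 1.1 and 1.2 are proved in Sections 4
and 5.

\medskip\noindent{\bf Notations}:
\begin{itemize}
\item $\|\cdot\|_2$ is the norm of $L^2(\R)$, and $F(s)=\int_0^sf$.
\item A solution is {\em localized} on $I$ if
$\sup_{t\in I}\|e^{\alpha|x|}u(t)\|_2<\infty$ for some $\alpha>0$.
\item The {\em reflection} is the map $u(t,x)\mapsto u(-t,-x)$. It preserves
\eqref{eq} and \eqref{N}.
\item $O(\Lambda^{-\infty})$ means $O(\Lambda^{-n})$ for every $n$.
\item $\omega$ is a fixed smooth function, equal to $1$ on $[-1,1]$ and
supported in $[-2,2]$.
\end{itemize}

\section{Review of monotonicity, smoothing and weak continuity}

The arguments of this section go back to \cite{Ka,MM2,LM}. We include proofs
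because we need to know how the constants depend on $f$.

Let $u$ be a solution with $\sup_t\|u(t)\|_{H^1}\leq M$. Then $|u|\leq M$ and
$u_t\in L^\infty H^{-2}$. By interpolation, $u$ is H\"older continuous with
values in $H^{3/4}$. In particular $u(t,x)\to0$ as $|x|\to\infty$, locally
uniformly in $t$. We shall also use the inequality
\begin{equation}\label{sob}
\|u\|_{L^\infty(x>y)}^2\leq2M\|u\|_{L^2(x>y)}.
\end{equation}
Put $N(s)=2(sf(s)-F(s))=O(|s|^3)$. Since $\partial_xf(u)\in L^\infty L^2$,
mollification in $x$ justifies Kato's identity
\begin{equation}\label{kato}
\frac d{dt}\int u^2\psi\,dx=\int\big[u^2(\psi_t+\psi_{xxx})
-3u_x^2\psi_x+N(u)\psi_x\big]dx
\end{equation}
for weights $\psi$ which are bounded with their derivatives. In particular
$\|u(t)\|_2$ is constant. For $\kappa>0$ let
$$
\psi(x)=\frac2\pi\arctan e^{\kappa x},\qquad
m(t,y)=\int u^2(t,x)\psi(x-y)\,dx.
$$
Then $0<\psi'\leq\kappa e^{-\kappa|x|}$, $\psi'''\leq\kappa^2\psi'$ and
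$\int_{x>y}u^2\leq2m(t,y)$.

\state{Lemma 2.1}{\em $(a)$ There is $V=V(f,M,\kappa)>0$ such that
$t\mapsto m(t,y+Vt)$ is nonincreasing for every $y$.

$(b)$ Let $\sigma>0$ and $\kappa^2=\sigma/4$. There are $\delta,C>0$, depending
only on $f,M,\sigma$, such that if
\begin{equation}\label{small}
|u(t,x)|\leq\delta\quad\mbox{for}\;\;t_1\leq t\leq t_0,\;\;
x\geq x_0+\sigma(t-t_0),
\end{equation}
then for all $R\geq0$,}
$$
m(t_0,x_0+R)\leq m\big(t_1,x_0+R+\tfrac\sigma2(t_1-t_0)\big)+Ce^{-\kappa R}.
$$

\pf For $(a)$ take $V=\kappa^2+\sup_{0<|s|\leq M}|N(s)|/s^2$ in \eqref{kato}.
For $(b)$ choose $\delta$ so that $|N(s)|\leq\sigma s^2/4$ for
$|s|\leq\delta$, and let $y(t)=x_0+R+\frac\sigma2(t-t_0)$. By \eqref{kato} and
\eqref{small},
$$
\frac d{dt}m(t,y(t))\leq\int_{|u|>\delta}N(u)\psi'(x-y(t))\,dx
\leq Ce^{-\kappa(R+\sigma(t_0-t)/2)}.
$$
Integration in $t$ gives the assertion. $\quad\Box$

\state{Lemma 2.2}{\em Let $u$ satisfy \eqref{N} and let $\sigma=\beta/2$. If
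\eqref{small} holds for all $t_1<t_0$, then
\begin{equation}\label{tail}
\int_{x>x_0+R}u^2(t_0,x)\,dx\leq Ce^{-\kappa R},\qquad R\geq0,
\end{equation}
with $C$ independent of $t_0$ and $x_0$. Moreover, a solution satisfying
\eqref{N} or \eqref{L} is localized on every compact interval.}

\pf To get \eqref{tail}, let $t_1\to-\infty$ in Lemma 2.1$(b)$ and use
\eqref{N}. By \eqref{N} and \eqref{sob}, $|u|\leq\delta$ on $x\geq\beta t$ when
$-t$ is large. Hence, if $t_0$ ranges over a compact interval, one $x_0$
satisfies \eqref{small} for all $t_1<t_0$. This gives exponential decay on the
right, and reflection gives it on the left. Under \eqref{L} with $u\neq0$, the
function $y$ is locally bounded because $u\in C(\R,L^2)$ and $\|u(t)\|_2$ is
constant. $\quad\Box$

\state{Lemma 2.3}{\em Let $\alpha>0$ and assume that
$\|u(t)\|_{H^1}+\|e^{\alpha x}u(t)\|_2\leq M$ on $[t_0,t_1]$. Then for every
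$s\in\mathbb N$ and $\tau>0$,
$$
\|e^{\alpha x}u(t)\|_{H^s}\leq C\quad\mbox{for}\;\;t_0+\tau\leq t\leq t_1,
$$
where $C$ depends only on $s,\tau,\alpha,M,t_1-t_0$ and
$\|f\|_{C^{s+2}[-M,M]}$.}

\pf The function $v=e^{\alpha x}u$ solves
$v_t+(\partial_x-\alpha)^3v=-(\partial_x-\alpha)(e^{\alpha x}f(u))$. Since
${\rm Re}\,(i\xi-\alpha)^3=3\alpha\xi^2-\alpha^3$, the linear semigroup maps
$H^r$ into $H^{r+\theta}$ with norm at most $Ct^{-\theta/2}$ on bounded time
intervals. Moser's inequality
$\|f(w)\|_{H^r}\leq C(\|w\|_{L^\infty})\|w\|_{H^r}$, applied on intervals of
unit length and summed, gives
$\|e^{\alpha x}f(u)\|_{H^r}\leq C\|v\|_{H^r}$ for $0\leq r\leq s$. Thus
Duhamel's formula, with $\theta=3/2$ in the integral term, turns a bound for $v$
in $H^r$ into a bound in $H^{r+1/2}$ at later times. We repeat this $2s$ times.
$\quad\Box$

\medskip
By Lemma 2.3 and reflection, a solution which is localized on $I$ is smooth in
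the interior of $I$. All its derivatives decay exponentially in $x$, locally
uniformly in $t$.

\state{Lemma 2.4}{\em Let $f_n\to f$ in $C^\infty_{\rm loc}$. Let $u_n$ be
solutions for $f_n$, uniformly bounded in $H^1$, on intervals which exhaust
$I$. Then a subsequence converges to a solution $u$ for $f$, locally uniformly
and weakly in $H^1$ for every $t$. If also $\|e^{\alpha|x|}u_n(t)\|_2\leq M$,
then $u$ obeys the same bound, and the convergence is in $C^\infty_{\rm loc}$ in
the interior of $I\times\R$.}

\pf The $u_n$ are bounded and equicontinuous, so the Arzel\`a-Ascoli theorem
applies. Locally uniform convergence suffices to pass to the limit in
\eqref{eq}. The last assertion follows from Fatou's lemma and Lemma 2.3.
$\quad\Box$

\medskip
In any class in which solutions are unique, Lemma 2.4 says that the flow map is
weakly continuous, jointly in the datum and the nonlinearity. Working with sets
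of solutions spares us a uniqueness assumption.

\section{Preliminary estimates}

Fix an even function $\widehat G\in C_0^\infty(\R)$ which is positive for
$1<|\lambda|<2$ and zero elsewhere, and put
$G(y)=\int\widehat G(\lambda)e^{i\lambda y}d\lambda$. In this section $\Lambda$
tends to infinity along a sequence, and
$$
\xi=\Lambda^{1/3}\eta,\qquad\phi=\xi x+\xi^3t.
$$
Our first lemma bounds from below the radiation of a crest which crosses a level
$a$. The difficulty is that other critical points might cancel it.

\state{Lemma 3.1}{\em Let $U_\Lambda\to U$ in
$C^\infty_{\rm loc}((-\tau,\tau)\times\R)$, where $U$ solves an equation of the
form \eqref{eq}. Assume that at $(0,0)$,
$$
U=a,\qquad U_x=0,\qquad U_{xx}\neq0,\qquad\mu:=U_t\neq0.
$$
Let $X>0$, and let $J$ be a compact interval of positive length on which
$|\mu|<\eta^3<2|\mu|$. Then there is $\tau_1\in(0,\tau)$ with the following
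property. Suppose that the functions $B_\Lambda(t,x,\eta)$, $\eta\in J$, are
supported in $|t|\leq\tau_1$, $|x|\leq X$, and converge in $C^\infty$ to a
function equal to $1$ at $t=x=0$. Then
$$
I_\Lambda(\eta)=\iint e^{i\phi}B_\Lambda\,G\big(\Lambda(U_\Lambda-a)\big)\,dxdt
$$
satisfies $\limsup_{\Lambda\to\infty}\Lambda^{3/2}\sup_J|I_\Lambda|>0$.}

\pf We argue in four steps, using the standard stationary and non-stationary
phase estimates \cite[Section 7.7]{Ho}.

\step1 Let $S$ be the set of $x\in[-X,X]$ such that $U=a$, $U_x=0$ and
$|U_t|\geq|\mu|/4$ at $(0,x)$. Where $U_x=0$, the equation gives
$U_{xxx}=-U_t$. So the points of the compact set $S$ are isolated zeros of
$U_x(0,\cdot)$, and $S=\{x_0=0,x_1,\dots,x_l\}$ is finite.

Around $(0,x_j)$ we choose a box in which $U_t\neq0$ and the level set $U=a$ is
a graph $t=T(x)$ which crosses the box from side to side. At $x_j$ we have
$T'=0$ and $T''=-U_{xx}/U_t$. If $T''(x_j)=0$, then
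$T'''(x_j)=-U_{xxx}/U_t=1$. We take the boxes disjoint and so narrow that in
each of them $|T''|$ or $|T'''|$ is bounded below. For $j=0$ this holds for
$T''$.

We cover the rest of $\{0\}\times[-X,X]$ by finitely many boxes, on the closure
of each of which $U\neq a$, or $U_x\neq0$, or $|U_t|<|\mu|/4$. Let $\tau_1$ be
smaller than the half-heights of all the boxes. We split $I_\Lambda$ by a
subordinate partition of unity in $x$, whose $j$-th member equals $1$ near
$x_j$.

The boxes of the second kind contribute $O(\Lambda^{-\infty})$. If $U\neq a$,
this is because $G$ decays rapidly. Otherwise we insert the definition of $G$
and obtain the phase
$\Lambda(\eta^3t+\Lambda^{-2/3}\eta x+\lambda(U_\Lambda-a))$ with
$1\leq|\lambda|\leq2$. Its $x$-derivative (if $U_x\neq0$) or its $t$-derivative
(if $|U_t|<|\mu|/4$) has modulus at least $c\Lambda$.

\step2 In the $j$-th box we use $(x,y)$ as coordinates, where $y=U_\Lambda-a$.
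Values of $y$ away from $0$ contribute $O(\Lambda^{-\infty})$. Near $y=0$ we
write $t=T_j(x)+yT_j^1(x,y)$; these functions depend on $\Lambda$ and converge
in $C^\infty$. After replacing $y$ by $y/\Lambda$, the contribution of the box
is, up to $O(\Lambda^{-\infty})$,
$$
I_j(\eta)=\Lambda^{-1}\int e^{i\xi x+i\xi^3T_j(x)}m_j(x,\eta)\,dx,
$$
$$
m_j(x,\eta)=\int e^{i\eta^3yT_j^1(x,y/\Lambda)}\,
\widetilde B_j(x,y/\Lambda,\eta)\,G(y)\,dy.
$$
Here $\widetilde B_j$ is the product of $B_\Lambda$, the cutoffs and the
Jacobian. Since $G$ is a Schwartz function, $m_j$ is bounded in $C^\infty$. It
has compact support in $x$.

\step3 The function $T_0$ has a unique critical point $x_\Lambda$, and
$x_\Lambda\to0$. Put $t_\Lambda=T_0(x_\Lambda)$. Uniformly on $J$,
$$
m_0(x_\Lambda,\eta)\to|\mu|^{-1}\int e^{i\eta^3y/\mu}G(y)\,dy
=2\pi|\mu|^{-1}\widehat G(\eta^3/\mu)>0.
$$
The phase $\Lambda(\eta^3T_0(x)+\Lambda^{-2/3}\eta x)$ has a nondegenerate
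critical point $x_\Lambda+O(\Lambda^{-2/3})$, with critical value
$\xi x_\Lambda+\xi^3t_\Lambda+O(\Lambda^{-1/3})$. Therefore, with a constant
$c_0\neq0$,
\begin{equation}\label{main}
e^{-i\xi x_\Lambda-i\xi^3t_\Lambda}I_0(\eta)=
\Lambda^{-3/2}\big(c_0\,\eta^{-3/2}\widehat G(\eta^3/\mu)+o(1)\big).
\end{equation}

\step4 Let $j\geq1$ and $\varrho=\Lambda^{-0.49}$. We may insert the factor
$\omega(T_j'/\varrho)$ in $I_j$ at the cost of $O(\Lambda^{-\infty})$. Indeed,
where $|T_j'|\geq\varrho$ we have $|\xi+\xi^3T_j'|\geq c\Lambda\varrho$, and
each integration by parts in $x$ gains
$(\Lambda\varrho^2)^{-1}=\Lambda^{-0.02}$.

By the choice of the boxes, the set $\{|T_j'|\leq2\varrho\}$ consists of at
most two intervals, each of length $O(\varrho^{1/2})$. On each of them $T_j$
varies by $O(\varrho^{3/2})=o(\Lambda^{-2/3})$. Passing to a subsequence, we may
assume that each interval shrinks to a point $x^*\neq0$, and that
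$z:=\Lambda^{2/3}(T_j-t_\Lambda)$ converges uniformly on it to some
$z^*\in[-\infty,\infty]$. The phase of
$e^{-i\xi x_\Lambda-i\xi^3t_\Lambda}I_j$ is
$$
\Lambda^{1/3}\big[\eta(x-x_\Lambda)+\eta^3z\big].
$$
The equation $x^*+3\eta^2z^*=0$ has at most one root in $J$. Choose
$\zeta\in C_0^\infty$, nonnegative and nonzero, supported in the interior of $J$
and away from the finitely many roots obtained in this way. On the support of
$\zeta$ the $\eta$-derivative of the phase has modulus at least
$c\Lambda^{1/3}(1+|z|)$, and the higher derivatives are
$O(\Lambda^{1/3}(1+|z|))$. Integration by parts in $\eta$ gives
$$
\int\zeta(\eta)e^{-i\xi x_\Lambda-i\xi^3t_\Lambda}I_j(\eta)\,d\eta
=O(\Lambda^{-\infty}),\qquad j\geq1.
$$
By \eqref{main}, the same integral with $I_\Lambda$ in place of $I_j$ equals
$\Lambda^{-3/2}(c_1+o(1))$ with $c_1\neq0$. $\quad\Box$

\medskip
For $M\in\mathbb N$ and $a\in\mathbb Q\setminus\{0\}$, let $\mathcal B(M,a)$ be
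the set of $g\in\mathcal X$ such that \eqref{eq} with $f=f_*+g$ has a solution
on $[-1/M,1/M]$ satisfying
\begin{equation}\label{B1}
\|u(t)\|_{H^1}+\|e^{|x|/M}u(t)\|_2\leq M\quad\mbox{for}\;\;|t|\leq1/M,
\end{equation}
\begin{equation}\label{B2}
u=a,\quad u_x=0,\quad|u_{xx}|\geq1/M,\quad|u_{xxx}|\geq1/M
\quad\mbox{at}\;\;(0,0).
\end{equation}

\state{Lemma 3.2}{\em The set $\mathcal B(M,a)$ is closed and has empty
interior.}

\pf It is closed by Lemma 2.4. Suppose that $g_0$ is an interior point, and put
$f_0=f_*+g_0$. Then there is an integer $K\geq10$ such that
$g_0+g\in\mathcal B(M,a)$ whenever $g\in\mathcal X$ is small in $C^{K-1}(\R)$.
Take $\chi\in C_0^\infty(\R\setminus\{0\})$ with $\chi(a)=1$, and let
$$
g_\Lambda(s)=\Lambda^{-K}\chi(s)G(\Lambda(s-a)).
$$
For large $\Lambda$ there is a solution $u$ for the nonlinearity
$f_0+g_\Lambda$ which satisfies \eqref{B1} and \eqref{B2}. All constants below
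are independent of $\Lambda$.

\step1 We compare $u$ with a solution of the unperturbed equation. By Lemma 2.3
and reflection, $u(t)$ is bounded in $H^6$ for $|t|\leq1/(2M)$. The problem is
locally well-posed in $H^6$, with a lifespan depending only on the norm of the
datum \cite{Ka}. So for some fixed $\tau>0$ there is a solution $U_\Lambda$ for
$f_0$ on $[-2\tau,2\tau]$, bounded in $H^6$, with
$U_\Lambda(-2\tau)=u(-2\tau)$.

Let $0<\alpha\leq1/M$. Apply Lemma 2.1$(a)$ to $U_\Lambda$ with
$\kappa=2\alpha$, multiply by $e^{\kappa y}$ and let $y\to\infty$. This bounds
$e^{\alpha x}U_\Lambda$ in $L^2$. By Lemma 2.3 and the equation,
\begin{equation}\label{sub}
|\partial_t^j\partial_x^kU_\Lambda|\leq C_{jk\eps}\,e^{\eps|x|}
\quad\mbox{for}\;\;|t|\leq\tau,\;\;j,k\geq0,\;\;\eps>0.
\end{equation}
The difference $w=u-U_\Lambda$ solves
$w_t+w_{xxx}+(\tilde bw)_x=-\partial_xg_\Lambda(u)$, where
$\tilde b=\int_0^1f_0'(U_\Lambda+sw)\,ds$ has a bounded $x$-derivative. The
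$L^2$ energy estimate gives
\begin{equation}\label{w}
\|w(t)\|_2\leq C\Lambda^{1-K}.
\end{equation}
By interpolation with the $H^6$ bounds, $w(t)\to0$ in $C^3(\R)$, uniformly in
$t$. Along a subsequence, $U_\Lambda\to U$ in $C^\infty_{\rm loc}$, and $U$
satisfies \eqref{B2}. Thus $U_t(0,0)=-U_{xxx}(0,0)\neq0$. Since $u$ decays
uniformly and $w$ is uniformly small, $\chi(U_\Lambda)$ is supported in a fixed
set $|x|\leq X$. Let $J$ and $\tau_1$ be as in Lemma 3.1.

\step2 We construct a test function. Let $b=f_0'(U_\Lambda)$ and
$\mathcal P=\partial_t+\partial_x^3+b\partial_x$. Then
$$
\mathcal P(e^{i\phi}A)=e^{i\phi}\big[-3\xi^2A_x+i\xi(3A_{xx}+bA)
+\mathcal PA\big].
$$
Take $\theta\in C_0^\infty(-\tau_1,\tau_1)$ with $\theta(0)=1$. Put $A_{-1}=0$,
$A_0=\theta(t)$, and define
$$
3\partial_xA_{j+1}=i(3\partial_x^2A_j+bA_j)+\mathcal PA_{j-1},\qquad
A_{j+1}(t,0)=0.
$$
By induction, each $A_j$ vanishes for $|t|\geq\tau_1$ and obeys bounds of the
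form \eqref{sub}. For $A=\sum_{j=0}^{3K}\xi^{-j}A_j$ and $\eta\in J$ we get
\begin{equation}\label{wkb}
|\mathcal P(e^{i\phi}A)|\leq C_\eps\,\xi^{1-3K}e^{\eps|x|}.
\end{equation}
Let $R=3KM\log\Lambda$ and $Z=\omega(x/R)e^{i\phi}A$. On the support of $Z$, the
factors $e^{\eps|x|}$ are bounded by arbitrarily small powers of $\Lambda$.

\step3 Put $r=f_0(u)-f_0(U_\Lambda)-bw=O(w^2)$. Testing the equation
$w_t+w_{xxx}+(bw+r+g_\Lambda(u))_x=0$ against $Z$, we find
$$
\iint Z_x\,g_\Lambda(U_\Lambda)=-\iint w\,\mathcal PZ
-\iint Z_x\big[r+g_\Lambda(u)-g_\Lambda(U_\Lambda)\big].
$$
The last integral is $O(\Lambda^{3-2K})$, by \eqref{w} and
$|g_\Lambda'|\leq C\Lambda^{1-K}$. By \eqref{w} and \eqref{wkb}, the same bound
holds for the contribution of $\omega(x/R)\mathcal P(e^{i\phi}A)$ to
$\iint w\,\mathcal PZ$.

The rest of $\mathcal PZ$ has the form $e^{i\phi}E$. Here $E$ is supported in
$|t|\leq\tau_1$, $R\leq|x|\leq2R$, and $E$ and each of its derivatives are
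$O(\Lambda)$. We write $w=u-U_\Lambda$. By \eqref{B1}, $\iint ue^{i\phi}E$ is
$O(\Lambda e^{-R/M})=O(\Lambda^{1-3K})$. By \eqref{sub} and integration by parts
in $t$, $\iint U_\Lambda e^{i\phi}E=O(\Lambda^{-\infty})$. Altogether,
$$
\iint Z_x\,g_\Lambda(U_\Lambda)=O(\Lambda^{3-2K})
\quad\mbox{uniformly for}\;\;\eta\in J.
$$
The left-hand side equals $i\xi\Lambda^{-K}I_\Lambda(\eta)$, with
$$
B_\Lambda=\chi(U_\Lambda)\big(A+(i\xi)^{-1}A_x\big)\to\chi(U)\theta
\quad\mbox{in}\;\;C^\infty.
$$
Hence $I_\Lambda=O(\Lambda^{3-K})$, which contradicts Lemma 3.1. $\quad\Box$

\medskip
We now define $\mathcal G$ to be the set of $g\in\mathcal X$ which lie in none
of the sets $\mathcal B(M,a)$ and satisfy $(f_*+g)^{(p)}(0)\neq0$. By Lemma 3.2
and Baire's theorem, $\mathcal G$ is a dense $G_\delta$ set.

\state{Corollary 3.3}{\em Let $g\in\mathcal G$ and $f=f_*+g$, and let $u$ be a
solution which is localized on an open interval. Then $u_t=0$ at every local
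extremum of $u(t,\cdot)$.}

\pf At a local extremum $u_x=0$, so $u_t=-u_{xxx}$. If $u_{xx}=0$ there, then
also $u_{xxx}=0$, and we are done. Suppose that $u_{xx}\neq0$ and $u_t\neq0$.
The critical point then continues as a smooth curve $x(t)$, along which
$\frac d{dt}u(t,x(t))=u_t\neq0$. At a nearby point of this curve $u$ takes a
value $a\in\mathbb Q\setminus\{0\}$. Translating that point to the origin, we
see that $g\in\mathcal B(M,a)$ for large $M$, a contradiction. $\quad\Box$

\section{The proof of Theorem 1.1}

Let $g\in\mathcal G$, and let $u\neq0$ satisfy \eqref{N} or \eqref{L}, with
$\|u(t)\|_{H^1}\leq M$. By Lemmas 2.2 and 2.3, $u$ is smooth and decays
exponentially with all its derivatives, locally uniformly in $t$. Corollary 3.3
applies to $u$. For $a\neq0$ we put
$$
c(a)=2F(a)/a^2.
$$
Note that $c(a)\to0$ as $a\to0$, and that $c(a)\neq0$ for small $a\neq0$ because
$f^{(p)}(0)\neq0$. The proof has six steps.

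\step1 {\em Level curves.} Call $a$ {\em regular} if it is a nonzero regular
value of $u:\R^2\to\R$. Such values are dense by Sard's theorem. At a point of a
regular level set, either $u_x\neq0$ or $u_t\neq0$. In the second case Corollary
3.3 shows that $u(t,\cdot)$ has no local extremum near this point. So in both
cases $u(t,\cdot)$ is strictly monotone on a small interval, for all nearby $t$,
and the level set is locally the graph of a continuous function of $t$.

The level set is compact over compact time intervals. Hence it is a finite union
of disjoint graphs $x=q(t)$, $t\in\R$, each of which is a smooth curve. Two
graphs, of equal or different levels, never meet, so their order does not depend
on $t$.

A {\em tube} is a region between two consecutive graphs of a regular level $a$
in which $u/a>1$. Let $B(t)$ be the extreme value of $u(t,\cdot)$ in a tube. It
is attained at interior points, where $u_t=0$. Thus $|B(t)-B(s)|\leq C|t-s|^2$
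locally, and $B$ is constant. We call it the {\em peak} of the tube.

\step2 {\em The speed of a crest.} Let $q_n$ be graphs of regular levels
$a_n\to A\neq0$. Assume that they are locally uniformly bounded, that
$q_n(t)\to\gamma(t)$, and that $u_x(t,\gamma(t))=0$ for every $t$. We claim that
for all $t_1<t_2$,
\begin{equation}\label{speed}
|\gamma(t_2)-\gamma(t_1)-c(A)(t_2-t_1)|\leq C\big(1+\sqrt{t_2-t_1}\big),
\end{equation}
where $C$ depends only on $A$, $M$ and $f$.

With $h=u_{xx}+f(u)$, the conservation laws for mass and energy read
$$
\big(\tfrac12u^2\big)_t+\big(uh-\tfrac12u_x^2-F(u)\big)_x=0,\qquad
\big(\tfrac12u_x^2-F(u)\big)_t=\big(u_xu_t+\tfrac12h^2\big)_x.
$$
We integrate them over the region $t_1<t<t_2$, $x>q(t)$, where $q=q_n$. Write
$a=a_n$, $c=c(a)$ and $k=h-cu$. On the curve we have $F(u)=ca^2/2$ and
$u_x\,dx=-u_t\,dt$. Green's formula gives
$$
\Big[\int_q^\infty\big(\tfrac12u_x^2-F(u)+\tfrac c2u^2\big)dx\Big]_{t_1}^{t_2}
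=-\frac12\int_{t_1}^{t_2}\big(k^2+u_xu_t+cu_x^2\big)\big|_{x=q(t)}\,dt,
$$
$$
\frac{a^2}2\big[q(t)-ct\big]_{t_1}^{t_2}
=\int_{t_1}^{t_2}\big(ak-\tfrac12u_x^2\big)\big|_{x=q(t)}\,dt
-\Big[\int_q^\infty\tfrac12u^2\,dx\Big]_{t_1}^{t_2}.
$$
As $n\to\infty$, the boundary terms containing $u_x$ tend to zero by dominated
convergence. The first identity then shows that
$\limsup_n\int_{t_1}^{t_2}k^2|_{x=q_n}dt\leq C$. The second identity and the
Cauchy-Schwarz inequality give \eqref{speed}.

\step3 {\em The peaks stay away from zero.} Consider a tube with peak $B$. Take
nested tubes with the same peak, whose levels tend to $B$. Their right
boundaries decrease to a function $\gamma$ with $u(t,\gamma(t))=B$. These points
are extrema of $u(t,\cdot)$, so \eqref{speed} holds with $A=B$.

Under \eqref{N}, the analogue of \eqref{sob} on left half-lines gives
$\gamma(t)\geq\beta t$ for large $t$, whence $c(B)\geq\beta$. Under \eqref{L},
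$\gamma-y$ is bounded, so $c(B)$ is the same number for all tubes. By the
properties of $c$ noted above, in both cases there is $b_0>0$ such that
$|B|\geq b_0$ for every tube.

\step4 {\em The last monotone branch.} Choose $x_1$ such that $u(0,x_1)\neq0$
and $|u(0,\cdot)|<b_0$ on $[x_1,\infty)$. Then $|u(0,\cdot)|$ is nonincreasing
there. Otherwise we would have $|u(0,x_2)|<|u(0,x_3)|$ with $x_1\leq x_2<x_3$,
and a regular level close to $u(0,x_3)$ would produce a tube with $|B|<b_0$.
Replacing $u$ by $-u$ and $f(s)$ by $-f(-s)$ if necessary, we assume that
$u(0,x_1)>0$.

For a regular value $a>0$ in the range of $u$, let $q_a$ be the rightmost graph
of level $a$. The function $u(t,\cdot)$ is nonincreasing on $[q_a(t),\infty)$ if
and only if, to the right of $q_a$, there is exactly one graph of each regular
level in $(0,a)$ and none of any other regular level. This condition does not
depend on $t$. Let $A>0$ be the supremum of the levels $a$ which satisfy it. As
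$a\uparrow A$ through regular values, $q_a(t)$ decreases to a limit $\gamma(t)$,
and $u(t,\cdot)$ is nonincreasing on $[\gamma(t),\infty)$, from $A$ to $0$. We
have $u_x(t,\gamma(t))=0$, since otherwise a level larger than $A$ would satisfy
the condition. Hence \eqref{speed} holds. From now on $c=c(A)$.

Monotonicity gives $u(t,\gamma(t)+R)\leq M/\sqrt R$. We also claim that
\begin{equation}\label{tight}
\lim_{R\to\infty}\,\sup_t\int_{\gamma(t)+R}^\infty u^2\,dx=0.
\end{equation}
Under \eqref{L} this holds because $\gamma-y$ is bounded. Under \eqref{N} we
have $c\geq\beta$ as in Step 3, so \eqref{speed} gives
$\gamma(t)\leq\gamma(t_0)+\frac\beta2(t-t_0)+C$ for $t\leq t_0$. Thus
\eqref{small} holds for all $t_1$, with $\sigma=\beta/2$ and
$x_0=\gamma(t_0)+C'$, where $C'$ is independent of $t_0$. Now \eqref{tight}
follows from \eqref{tail}.

\step5 {\em The monotonicity formula.} We pass to the frame moving with speed
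$c$ and keep the same notation. Put
$$
P(s)=\tfrac c2s^2-F(s),\quad k=u_{xx}-P'(u),\quad
e=\tfrac12u_x^2+P(u),\quad W=\tfrac12u_x^2-P(u).
$$
Then $P(A)=0$ and
$$
u_t=-k_x,\qquad W_x=u_xk,\qquad e_t=\big(u_xu_t+\tfrac12k^2\big)_x.
$$
Let $a<A$ be regular and positive. The weight $a-u$ vanishes on $q_a$, and
$u_x^2-e=W$. Hence, in the sense of integration in $t$,
\begin{align*}
\frac d{dt}\int_{q_a}^\infty(a-u)e\,dx
&=\int_{q_a}^\infty\Big[u_x\big(u_xu_t+\tfrac12k^2\big)-u_te\Big]dx\\
&=\int_{q_a}^\infty\Big[-Wk_x+\tfrac12k^2u_x\Big]dx
=(Wk)\big|_{x=q_a}+\frac32\int_{q_a}^\infty k^2u_x\,dx.
\end{align*}
Let $a\uparrow A$. The boundary term tends to zero, because $W=0$ at
$\gamma(t)$. Since $u_x\leq0$ on the branch, we obtain
\begin{equation}\label{mono}
\mathcal E(t_2)-\mathcal E(t_1)=-\frac32\int_{t_1}^{t_2}D(t)\,dt,
\end{equation}
where
$$
\mathcal E(t)=\int_{\gamma(t)}^\infty(A-u)e\,dx,\qquad
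D(t)=\int_{\gamma(t)}^\infty k^2|u_x|\,dx.
$$

\step6 {\em Conclusion.} As $\mathcal E$ is bounded, there are $t_n\to-\infty$
with $D(t_n)\to0$. From $W_x=u_xk$ and $\int_\gamma^\infty|u_x|=A$ we get
\begin{equation}\label{W}
\sup_{x\geq\gamma(t_n)}|W(t_n,x)|\leq\sqrt{AD(t_n)}\to0.
\end{equation}
Since $P(u)\geq-W$ and $u$ takes every value in $(0,A]$ on the branch, it
follows that $P\geq0$ on $[0,A]$. Completing the square, we find for every $t$
$$
\mathcal E(t)=\mathcal E_0+\frac12\int_{\gamma(t)}^\infty
(A-u)\big(|u_x|-\sqrt{2P(u)}\big)^2dx,\qquad
\mathcal E_0=\int_0^A(A-s)\sqrt{2P(s)}\,ds.
$$
The square is at most $2|W|$, and also at most $u_x^2+Cu^2$. At $t=t_n$, the
integral over $[\gamma,\gamma+R]$ therefore tends to zero by \eqref{W}. Also by
\eqref{W}, $u_x(t_n,\cdot)$ is bounded on the branch uniformly in $n$, so that
$$
\int_{\gamma+R}^\infty u_x^2\,dx\leq Cu(t_n,\gamma+R)\leq C/\sqrt R.
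$$
Together with \eqref{tight}, this shows that $\mathcal E(t_n)\to\mathcal E_0$.
But $\mathcal E$ is nonincreasing and $\mathcal E\geq\mathcal E_0$. Hence
$\mathcal E$ is constant and $D=0$ almost everywhere.

Fix a regular $a\in(0,A)$. On the open set $\{x>q_a(t),\ u_x<0\}$ we have $k=0$,
and hence $u_t=0$. This set meets every line $t=\mbox{const}$. The function
$v=u_t$ solves $v_t+v_{xxx}-cv_x+(f'(u)v)_x=0$, so $v\equiv0$ by Theorem A.1 in
the appendix. Thus $u=Q(x)$ in the moving frame, and $Q''+f(Q)=cQ$.

Finally, $c\geq0$ because $P\geq0$ near $0$. If $c=0$, then
$|Q'|=\sqrt{-2F(Q)}\leq C|Q|^{3/2}$, which is impossible for a nonzero,
exponentially decaying function. So $c>0$, and $u$ is a solitary wave.
$\quad\Box$

\section{The proof of Theorem 1.2}

\step1 {\em Invariant measures.} Let $\|u(t)\|_{H^1}\leq M$ and
$0<\sigma\leq\gamma'\leq\ell$. After a translation, $\gamma(0)=0$. For $t<0$ put
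$u(t)=u(0)$ and $\gamma(t)=\sigma t$. Let $Y$ be the set of pairs $(v,\rho)$
such that
$$
\|v(t)\|_{H^1}\leq M,\quad\|v(t)-v(s)\|_{H^{-2}}\leq C|t-s|,\quad
\rho(0)=0,\quad\sigma\leq\rho'\leq\ell,
$$
where $C$ is chosen so that $(u,\gamma)\in Y$. Under locally uniform
convergence, $Y$ is a compact metrizable space. It carries the continuous flow
$$
\Theta_s(v,\rho)=\big(v(s+\cdot,\rho(s)+\cdot),\ \rho(s+\cdot)-\rho(s)\big).
$$
Let $\nu$ be any weak limit, as $T\to\infty$, of the measures
$\nu_T=T^{-1}\int_0^T\delta_{\Theta_s(u,\gamma)}ds$. It is an invariant
probability measure, supported in the set of limit points of
$\Theta_s(u,\gamma)$ as $s\to\infty$. By Lemma 2.4, for every such limit point
$v$ is a solution on $\R$.

\step2 {\em For $\nu$-almost every $(v,\rho)$, $v$ satisfies \eqref{N} with
$\beta=\sigma/2$.} For $\eps>0$, the closed sets
$\{\int_{|x|>R}v^2(0,x)\,dx\leq\eps\}$, $R\in\mathbb N$, cover $Y$. By
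Birkhoff's theorem, for almost every $(v,\rho)$ and every rational $\eps>0$
there is $R$ such that the times $t'$ with
\begin{equation}\label{good}
\int_{|x-\rho(t')|>R}v^2(t',x)\,dx\leq\eps
\end{equation}
have a positive density, both at $+\infty$ and at $-\infty$. So for large $t$
there is such a time $t'\geq t$ with $t'-t=o(t)$.

Define $m$ with $v$ in place of $u$, and put
$m^-(t,y)=\|v\|_2^2-m(t,y)\geq\frac12\int_{x<y}v^2$. By Lemma 2.1$(a)$ and
\eqref{good}, for a large $R'$ independent of $t$,
$$
m^-\big(t,\rho(t')-R'-V(t'-t)\big)\leq m^-\big(t',\rho(t')-R'\big)\leq2\eps.
$$
Since $\rho(t')\geq\sigma t$, we get $\int_{x<\sigma t/2}v^2(t,x)\,dx\leq4\eps$
for large $t$. The limit $t\to-\infty$ is treated by reflection.

By Theorem 1.1, $v$ is $\nu$-almost surely zero or a solitary wave. The
continuous function $d(v(0),\mathcal S\cup\{0\})$ therefore has integral zero
for every limit measure $\nu$. This proves $(i)$.

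\step3 {\em The front.} Assume that $\int_{x>\beta T_n}u^2(T_n)\,dx\geq\eps_0>0$
for some $\beta>0$ and $T_n\to\infty$. Let $\sigma=\beta/2$, and take
$\kappa,\delta$ from Lemma 2.1$(b)$. Choose $x_0$ with $|u(0,x)|<\delta$ for
$x\geq x_0$, and define
$$
\Gamma(t)=\sigma t+\sup\Big(\{x_0\}\cup
\{x-\sigma s:\ 0\leq s\leq t,\ |u(s,x)|\geq\delta\}\Big).
$$
Then $\Gamma(t)-\sigma t$ is nondecreasing, and \eqref{small} holds on $[0,t]$
with $\Gamma(t)$ as the base point. Hence
\begin{equation}\label{front}
m(t,\Gamma(t)+R)\leq m(0,x_0+R)+Ce^{-\kappa R}\to0\quad\mbox{as}\;\;R\to\infty,
\end{equation}
uniformly in $t$. It follows that $\Gamma(T_n)\geq\beta T_n-C$. By
\eqref{front}, Lemma 2.1$(a)$ and \eqref{sob}, for a fixed large $R$ we have
$|u(s,x)|<\delta$ when $t\leq s\leq t+1$ and $x\geq\Gamma(t)+R+V$. So
$\Gamma(t+1)-\Gamma(t)\leq\ell$ for some constant $\ell$.

Let $\gamma$ be the piecewise linear function which agrees with $\Gamma$ at the
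integers. Then $\sigma\leq\gamma'\leq\ell$ and $|\gamma-\Gamma|\leq\ell$. At
least $\sigma T_n/\ell-C$ integers $j\in[0,T_n]$ satisfy
$\Gamma(j+1)-\Gamma(j)>\sigma$. For each of them there is a point $(s,x)$ with
$$
j\leq s\leq j+1,\qquad\Gamma(j)\leq x\leq\Gamma(j+1),\qquad|u(s,x)|\geq\delta.
$$
Apply Steps 1 and 2 to this $\gamma$, with $\nu$ a limit of the $\nu_{T_n}$. The
closed set $\{\max_{|t|\leq1,\,|x|\leq\ell}|v|\geq\delta\}$ has $\nu$-measure at
least $\sigma/\ell$. So the support of $\nu$ contains a solitary wave. Thus
$u(t_n,\cdot+\gamma(t_n))\to Q\in\mathcal S$ locally uniformly, for some
$t_n\to\infty$. By \eqref{front}, the convergence holds in $L^2(x>-R)$ for every
$R$. Taking $x_n=\gamma(t_n)$ and $R_n\to\infty$ slowly, we obtain $(ii)$.
$\quad\Box$

\state{Remark}Theorem 1.2 does not give a decomposition of $u(t)$ for all large
times. Our rigidity argument needs exponential decay, and Lemma 2.2 derives it
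only for structures which move to the right. We have not excluded slowly
decaying structures which stand still or move to the left, nor the repeated
refocusing of radiation. These are the obstacles we see to full soliton
resolution for generic $f$.

\section*{Appendix: A unique continuation theorem}

In Section 4 we used the following special case of a theorem of Saut and
Scheurer \cite{SS}.

\state{Theorem A.1}{\em Let $v$ be a smooth solution of
$v_t+v_{xxx}+r_1v_x+r_0v=0$ in $I\times\R$, where $I$ is an open interval and
$r_0,r_1$ are smooth. If $v$ vanishes on an open set $\Omega$, then it vanishes
on every line $t={\rm const}$ which meets $\Omega$.}

\end{document}
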